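\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}

\newcommand\oo{\mathcal O}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\ZZ{\mathbb Z}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathcal{E}nd}
\newcommand\ev{\mathrm{ev}}

\begin{document}

\title[Brill-Noether existence in arbitrary rank]{A Brill-Noether existence theorem for vector bundles of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be the expected dimension of the locus of stable bundles of rank $n$ and degree $d$ with $k$ sections on a curve of genus $g$. We assume that $k$ and $k-d+n(g-1)$ are at least $n$, since non-emptiness is understood otherwise. We prove that, if $\rho>4n^2$, then on a general curve this locus has a generically smooth component of dimension $\rho$, and every smooth curve carries a semistable bundle with these invariants. The rank may be arbitrarily large with respect to the genus, and an error term quadratic in $n$ cannot be avoided. When $n$ divides $k$ or $k-d$, we show that the condition $\rho\geq 0$ already gives semistable bundles. In particular, the classical existence theorem for line bundles extends to stable bundles of rank two and odd degree. We glue two bundles on curves of genus at most one at many points. This makes the Brill-Noether conditions linear and turns the injectivity of the Petri map into an interpolation problem on a product of two curves.
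\end{abstract}

\maketitle

\section{Introduction}
The existence theorem of Kempf \cite{kempf} and Kleiman-Laksov \cite{kl} asserts that a smooth curve carries a line bundle of given degree with a given number of sections whenever the Brill-Noether number is nonnegative. Finding its analogue for vector bundles is the basic problem of higher rank Brill-Noether theory (cf. \cite{bmno,newstead}).

Let $C$ be a smooth projective curve of genus $g\geq 2$ and fix $n\geq 2$. The Brill-Noether locus $B(n,d,k)$ parametrizes the stable bundles $E$ on $C$ of rank $n$ and degree $d$ such that $h^0(E)\geq k$. We set
$$
k':=k-d+n(g-1),\qquad \rho=\rho(n,d,k):=n^2(g-1)+1-kk'.
$$
Thus, $h^0(E)=k$ is equivalent to $h^1(E)=k'$. At such a point, $B(n,d,k)$ is smooth of dimension $\rho$ if and only if the Petri map
$$
H^0(E)\otimes H^0(E^\vee\otimes\omega_C)\to H^0(\End(E)\otimes\omega_C)
$$
is injective. For $k\leq n$, non-emptiness is decided by the results in \cite{bgn,mercat2}, and Serre duality then covers the case $k'\leq n$. We therefore focus on the range $k,k'\geq n$.

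The main general result in this range is due to Teixidor i Bigas \cite{teixidor}, and was extended to arbitrary smooth curves by Mercat \cite{mercat2}. Up to some boundary cases, it gives non-emptiness when
\begin{equation}\label{teix}
\left\lceil \frac kn\right\rceil\left\lceil \frac{k'}n\right\rceil\leq g-1.
\end{equation}
Without the two roundings, (\ref{teix}) would be the inequality $\rho\geq 1$. However, the roundings produce an error in the slope $d/n$ that is linear in the genus. For instance, when $k/n=5/2$, bundles are expected from slope about $3g/5$ on, while (\ref{teix}) requires slope about $2g/3$. Further regions have been covered by bundles of slope less than $2$ and their twists \cite{bgn,mercat1,bmno}, by dual spans of linear series, for which $k=n+1$ \cite{bbn}, and by tensor products \cite{hhn,bn}.

We prove that both roundings can be removed, at the price of replacing $g-1$ with $g-5$.

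\begin{thm}\label{main}
Assume $k,k'\geq n$ and $\rho>4n^2$. Then, the following hold:
\begin{itemize}
\item[(i)] Every smooth curve of genus $g$ carries a semistable bundle $E$ of rank $n$ and degree $d$ with $h^0(E)\geq k$.
\item[(ii)] A general curve of genus $g$ carries a stable bundle $E$ of rank $n$ and degree $d$ with $h^0(E)=k$ and injective Petri map. In particular, $B(n,d,k)$ has a generically smooth component of dimension $\rho$.
\end{itemize}
\end{thm}

We do not claim that the constant $4$ is optimal. On the other hand, the bound $4n^2$ cannot be replaced with any function which is $o(n^2)$, even for fixed $g\geq 3$ (cf. Remark \ref{quadratic}). Under a divisibility assumption, no error term is needed:

\begin{thm}\label{sharp}
Assume that $k,k'\geq n$, that $n$ divides $k$ or $k'$, and that $\rho\geq 0$. Then, statement (i) of Theorem \ref{main} holds. Statement (ii) holds as well, except possibly when $\rho=1$ and $\gcd(n,d)>1$.
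\end{thm}

The exception cannot be dropped, because $\rho(n,n,n)=1$ and $B(n,n,n)$ is empty by \cite{bgn}. If $n=2$ and $d$ is odd, then one of $k$, $k'$ is even and semistable bundles are stable. Hence, for $d$ odd and $k,k'\geq 2$, the locus $B(2,d,k)$ is non-empty on every smooth curve whenever $\rho\geq 0$.

The proof of Theorem \ref{sharp} also shows that, in every rank and genus, the expected slope is attained up to an error smaller than one:

\begin{thm}\label{slope}
If $k\geq n$ and $k\lceil k'/n\rceil\leq n(g-1)$, then statement (i) of Theorem \ref{main} holds. In particular, if $k\geq n$ and $\rho(n,d_0,k)\geq 1$, it holds for all $d\geq d_0+n-1$.
\end{thm}

Our results only concern existence. They leave open some of the cases with $0\leq\rho\leq 4n^2$, and say nothing about loci with $\rho<0$, which can be non-empty even on a general curve (cf. \cite{newstead}).

As in \cite{teixidor}, we argue by degeneration, but we do not use limit linear series. Our curves have two smooth components meeting at many points, like the binary curves used by Caporaso \cite{caporaso} in rank one. On the first component we fix a bundle with $k$ sections, which will be the restriction of $E$. On the second one we fix a bundle with $k'$ sections, which will be the restriction of $E^\vee\otimes\omega$. The condition $h^0(E)=k$ then amounts to $kk'$ \emph{linear} equations on the gluing matrices, and the Petri map is injective if these equations are independent. Independence is an interpolation statement on the product of the two components. We prove it by letting the points approach a fibre, in the spirit of the Horace method (cf. \cite{ah}). Elliptic components are used because they carry semistable bundles of every slope, and this is what removes the roundings in (\ref{teix}).

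Section 2 contains the smoothing criterion and the gluing construction. The interpolation results are obtained in Section 3. In Section 4 we prove the three theorems and discuss the error term.

\subsection{Notation and preliminaries}
We work over $\CC$, and all curves are connected and projective. The slope of a vector bundle $E$ is denoted by $\mu(E)$, and its fibre at a point $x$ by $E_x$. For $b\geq 1$, we write $P_b:=H^0(\PP^1,\oo(b-1))$ for the space of polynomials of degree less than $b$.

Every nodal curve can be smoothed, and a vector bundle on it deforms along with the curve because $H^2(\End(E))=0$. On a fixed smooth curve, the stack of bundles of given rank and degree is irreducible (cf. \cite[Corollary A.5]{hoffmann}).

We call a bundle on a smooth curve of genus one \emph{regular} if it is a direct sum of pairwise non-isomorphic stable bundles of the same slope. We need the following consequence of Atiyah's classification.

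\begin{thm}[\cite{atiyah,tu}]\label{atiyah}
On a smooth curve of genus one, a general vector bundle of any given rank and degree is regular.
\end{thm}

A regular bundle $A$ is semistable. Hence $H^0(A)=0$ if $\deg A<0$, while $H^1(A)=0$ and $h^0(A)=\deg A$ if $\deg A>0$. The subbundles of $A$ of slope $\mu(A)$ are the sums of some of its stable summands, so there are finitely many of them. Duals of regular bundles and their twists by line bundles are regular.

\section{Petri systems on reducible curves}
In this section, $X_1$ and $X_2$ are smooth curves of genera $g_1$ and $g_2$. Given distinct points $x_1,\ldots,x_s\in X_1$ and distinct points $y_1,\ldots,y_s\in X_2$, we denote by $X$ the curve obtained by identifying $x_i$ and $y_i$ to a node $p_i$ for every $i$. We assume that its arithmetic genus $g=g_1+g_2+s-1$ is at least $2$.

\begin{df}
A \emph{Petri system} of type $(n,d,k)$ on $X$ is a pair $(E,V)$, where $E$ is a vector bundle of rank $n$ and total degree $d$, and $V\subset H^0(E)$ is a $k$-dimensional subspace such that the multiplication map
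$$
V\otimes H^0(E^\vee\otimes\omega_X)\to H^0(\End(E)\otimes\omega_X)
$$
is injective. A \emph{critical pair} for $E$ consists of two subbundles $F_j\subset E\vert_{X_j}$, $j=1,2$, of the same rank $f$ with $0<f<n$, which satisfy $\mu(F_j)=\mu(E\vert_{X_j})$ and have the same fibre at every node.
\end{df}

The following smoothing criterion combines standard arguments (cf. \cite{teixidor,mercat2} and, for stability, \cite[Section 2]{clv}).

\begin{prop}\label{smoothing}
Let $(E,V)$ be a Petri system of type $(n,d,k)$ on $X$ such that $E\vert_{X_1}$ and $E\vert_{X_2}$ are semistable. Then, statement (i) of Theorem \ref{main} holds. If moreover $V=H^0(E)$ and $E$ has no critical pair, then statement (ii) holds.
\end{prop}
\begin{proof}
Let $\mathcal X\to S$ be a versal family of nodal curves with $\mathcal X_0=X$. We may assume that $S$ is smooth and irreducible, and its general point corresponds to a general curve of genus $g$. Since deformations of bundles are unobstructed, there are a smooth morphism $T\to S$, a point $t$ in the fibre $T_0$, and a bundle $\mathcal E$ on $\mathcal X\times_ST$ with $\mathcal E_t=E$, such that the Kodaira-Spencer map of $T_0$ at $t$ surjects onto $H^1(\End(E))$.

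After shrinking $T$, the cohomology of the bundles in the family is computed by a map
$$
\gamma:H^0(E)\otimes\oo_T\to H^1(E)\otimes\oo_T
$$
vanishing at $t$. Its derivative along $T_0$ is the cup product with the Kodaira-Spencer class. Let $T'\subset T$ be the zero scheme of the restriction of $\gamma$ to $V\otimes\oo_T$. By Serre duality, our hypothesis means that the cup product
$$
H^1(\End(E))\to\Hom(V,H^1(E))
$$
is surjective. Therefore, $T'\to S$ is smooth at $t$. Shrinking again, we assume that $T'$ is irreducible and smooth over $S$. All bundles parametrized by $T'$ have at least $k$ sections. If $V=H^0(E)$, they have exactly $k$ sections. In this case their Petri maps are injective near $t$, because the derivative of $\gamma$ along the fibres of $T\to S$ remains surjective.

Next, we check (semi)stability at the geometric generic point of $T'$. Consider a subbundle of the generic bundle of rank $f$, with $0<f<n$, and of degree $e$. Taking a flat limit over a discrete valuation ring, we obtain a subsheaf $F\subset E$ which has rank $f$ on both components and satisfies $\chi(F)=e+f(1-g)$. Let $F_j\subset E\vert_{X_j}$ be the saturation of the image of $F$. Then $F$ has finite colength in the kernel of the difference map $F_1\oplus F_2\to\bigoplus_iE_{p_i}$. Comparing Euler characteristics, we get
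\begin{equation}\label{limit}
e\leq \deg F_1+\deg F_2-\sum_{i=1}^s\bigl(\dim(F_{1,p_i}+F_{2,p_i})-f\bigr).
\end{equation}
As the two restrictions of $E$ are semistable, (\ref{limit}) yields $e\leq fd/n$, and equality forces $(F_1,F_2)$ to be a critical pair. Hence the generic bundle is semistable, and it is stable if there is no critical pair. Since $T'$ dominates $S$, this proves (ii) under the additional hypotheses, and it proves (i) for a general curve.

Finally, any smooth curve of genus $g$ is a specialization of the generic one. After a finite base change, a semistable bundle on the generic curve has a semistable limit, by Langton's semistable reduction \cite{langton}. The limit has at least $k$ sections by semicontinuity.
\end{proof}

In order to construct Petri systems, we introduce a numerical invariant. Let $A$ and $G$ be vector bundles on $X_1$ and $X_2$ respectively, and let $V\subset H^0(A)$ and $W\subset H^0(G)$ be subspaces. Any $s$-tuple $Z=((x_i,y_i))_{1\leq i\leq s}$ of points of $X_1\times X_2$ defines a map
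$$
\ev_Z:V\otimes W\to\bigoplus_{i=1}^sA_{x_i}\otimes G_{y_i},\qquad v\otimes w\mapsto (v(x_i)\otimes w(y_i))_i.
$$

\begin{df}
The \emph{interpolation number} $\sigma(V,W)$ is the least $s\geq 0$ such that $\ev_Z$ is injective for some $s$-tuple $Z$.
\end{df}

This number is finite, since $V\otimes W$ is a space of sections of $A\boxtimes G$, and it is symmetric in $V$ and $W$. If $s\geq\sigma(V,W)$, then $\ev_Z$ is injective for a general $s$-tuple $Z$.

Assume now that $A$ and $G$ both have rank $n$, and let $X$ be the nodal curve defined by $Z$. Set
$$
G^*:=G^\vee\otimes\omega_{X_2}(y_1+\cdots+y_s).
$$
The residue identifies $G^*_{y_i}$ with $G_{y_i}^\vee$. Hence, a collection $\phi=(\phi_i)$ of isomorphisms $\phi_i:A_{x_i}\to G^\vee_{y_i}$ glues $A$ and $G^*$ to a vector bundle $E_\phi$ on $X$. The space $\bigoplus_i\Hom(A_{x_i},G_{y_i}^\vee)$ is dual to the target of $\ev_Z$. We denote by $\Phi$ the annihilator of the image of $\ev_Z$ in this space.

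\begin{prop}\label{gluing}
Assume $H^1(A)=H^1(G)=0$ and $W=H^0(G)$. Let $Z$ be a general $s$-tuple with $s\geq\sigma(V,W)+1$. Then, the following are satisfied:
\begin{itemize}
\item[(a)] Every projection $\Phi\to\Hom(A_{x_i},G^\vee_{y_i})$ is surjective. In particular, a general $\phi\in\Phi$ consists of isomorphisms.
\item[(b)] For such a $\phi$, the bundle $E_\phi$ has degree $h^0(A)-h^0(G)+n(g-1)$, and restriction to $X_1$ identifies $H^0(E_\phi)$ with a subspace of $H^0(A)$ containing $V$.
\item[(c)] The pair $(E_\phi,V)$ is a Petri system.
\end{itemize}
\end{prop}
\begin{proof}
Since $Z$ is general, $\ev_Z$ remains injective after any one of the $s$ points is removed. Thus its image meets each summand $A_{x_i}\otimes G_{y_i}$ trivially. This is the dual of (a).

Write $E:=E_\phi$ and consider the exact sequence
$$
0\to G^\vee\otimes\omega_{X_2}\to E\to A\to 0.
$$
It gives $\chi(E)=h^0(A)-h^0(G)$, whence the formula for the degree. As $H^0(G^\vee\otimes\omega_{X_2})=H^1(G)^\vee=0$, the restriction $H^0(E)\to H^0(A)$ is injective. A section $v\in H^0(A)$ lies in its image if and only if $G^*$ has a section with residue $\phi_i(v(x_i))$ at $y_i$ for all $i$. By Serre duality, this is equivalent to
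$$
\sum_{i=1}^s\langle\phi_i(v(x_i)),w(y_i)\rangle=0\quad\text{for all }w\in H^0(G).
$$
These equations hold for every $v\in V$ because $\phi\in\Phi$, and (b) follows.

The restriction of $E^\vee\otimes\omega_X$ to $X_2$ is $G$. A section of $E^\vee\otimes\omega_X$ vanishing on $X_2$ lies in $H^0(A^\vee\otimes\omega_{X_1})=H^1(A)^\vee=0$. Hence, $H^0(E^\vee\otimes\omega_X)$ is a subspace of $W$. The fibre of $\End(E)\otimes\omega_X$ at $p_i$ is $A_{x_i}\otimes G_{y_i}$, and the composition
$$
V\otimes H^0(E^\vee\otimes\omega_X)\to H^0(\End(E)\otimes\omega_X)\to\bigoplus_{i=1}^sA_{x_i}\otimes G_{y_i}
$$
is a restriction of $\ev_Z$. It is therefore injective, and so is the first arrow.
\end{proof}

\section{Interpolation on a product of two curves}
We first bound the interpolation number on the product of an elliptic curve and a line.

\begin{lem}\label{cycle}
Let $m\geq k\geq n$ and $b\geq 1$. There exist a smooth curve $Y$ of genus one, a regular bundle $A$ on $Y$ of rank $n$ and degree $m$, and a $k$-dimensional subspace $V\subset H^0(A)$ such that
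$$
\sigma(V,P_b)\leq\left\lceil\frac{kb}{n}\right\rceil.
$$
\end{lem}
\begin{proof}
Set $s:=\lceil kb/n\rceil$ and fix distinct numbers $t_1,\ldots,t_s\in\CC$. We look for $Y$, $A$, $V$ and points $x_i\in Y$ such that the map
\begin{equation}\label{line}
V\otimes P_b\to\bigoplus_{i=1}^sA_{x_i},\qquad v\otimes q\mapsto(q(t_i)v(x_i))_i
\end{equation}
is injective.

On a fixed $Y$, the pairs $(A,V)$ with $H^1(A)=0$ form an irreducible family, and injectivity is an open condition. By Theorem \ref{atiyah}, it is thus enough to find an example with $H^1(A)=0$, not necessarily regular. We may also assume $m=k$. Indeed, any $A$ is a subsheaf of a bundle of any larger degree that agrees with it near the points $x_i$, and the vanishing of $H^1$ is preserved.

If $k=n$, take $A=\oo_Y(x)^{\oplus n}$ and $x_i\neq x$. Then $s=b$, and (\ref{line}) is injective because a nonzero element of $P_b$ has fewer than $b$ roots.

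Let now $k>n$. We first work on a cycle $Y_0$ of $k$ projective lines $L_j$, $j\in\ZZ/k$. We use coordinates $(u:v)$ on each line, and denote by $o_j$ the node where $(0:1)\in L_{j-1}$ is attached to $(1:0)\in L_j$. Let $V$ be a vector space with basis $(e_j)_{j\in\ZZ/k}$, and let $\epsilon_1,\ldots,\epsilon_{n-1}$ be the standard basis of $\CC^{n-1}$. The indices $j,\ldots,j+n$ are distinct modulo $k$, so we can define a surjection
$$
V\otimes\oo_{L_j}\to\oo_{L_j}(1)\oplus\oo_{L_j}^{\oplus (n-1)}
$$
by setting
$$
e_j\mapsto(u,0),\qquad e_{j+n}\mapsto(v,0),\qquad e_{j+i}\mapsto(0,\epsilon_i)\ \text{ for }1\leq i\leq n-1,
$$
and by sending the other basis vectors to zero. At $o_j$, the maps on $L_{j-1}$ and on $L_j$ give the same quotient of $V$, namely, the projection onto the coordinates indexed by
$$
I_j:=\{j,j+1,\ldots,j+n-1\}\subset\ZZ/k.
$$
They therefore glue to a quotient bundle $A_0$ of $V\otimes\oo_{Y_0}$ of rank $n$ and degree $k$.

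A section of $A_0^\vee\subset V^\vee\otimes\oo_{Y_0}$ is a linear form on $V$ whose support lies in every $I_j$, and hence is zero. Since $\omega_{Y_0}$ is trivial, we get $H^1(A_0)=0$ and $h^0(A_0)=k$. The map $V\to H^0(A_0)$ is injective because the sets $I_j$ cover $\ZZ/k$, so $V=H^0(A_0)$.

Take $x_i:=o_{(i-1)n}$ for $1\leq i\leq s$. The sets $I_0,I_n,\ldots,I_{(s-1)n}$ list the residues of $0,1,\ldots,sn-1$. As $sn\geq kb$ and $n<k$, every $j\in\ZZ/k$ lies in $I_{(i-1)n}$ for at least $b$ values of $i$. If $\sum_je_j\otimes q_j$ is in the kernel of (\ref{line}), then $q_j(t_i)=0$ for all these values of $i$, and thus $q_j=0$. Hence (\ref{line}) is injective for $A_0$.

By openness, we can move the $x_i$ to smooth points of $Y_0$. We then smooth $Y_0$, and deform $A_0$ and the points along with it. All sections of $A_0$ deform since $H^1(A_0)=0$, and (\ref{line}) remains injective on nearby smooth fibres.
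\end{proof}

The next lemma allows us to replace the line with an arbitrary curve.

\begin{lem}\label{horace}
Let $A$ and $G$ be vector bundles on smooth curves $X_1$ and $X_2$, and let $V\subset H^0(A)$. For any $y\in X_2$ and $b\geq 1$, one has
$$
\sigma(V,H^0(G))\leq\sigma(V,P_b)+\sigma(V,H^0(G(-by))).
$$
\end{lem}
\begin{proof}
Choose a general tuple $Z'$ of $\sigma(V,H^0(G(-by)))$ points. None of them lies on $X_1\times\{y\}$, so the kernel $U$ of $\ev_{Z'}$ on $V\otimes H^0(G)$ satisfies
\begin{equation}\label{residual}
U\cap\bigl(V\otimes H^0(G(-by))\bigr)=0.
\end{equation}
Set $s:=\sigma(V,P_b)$ and fix points $(x_i,t_i)\in X_1\times\CC$, $1\leq i\leq s$, for which the map (\ref{line}) is injective. Let $z$ be a holomorphic coordinate centered at $y$. For small $\varepsilon\neq 0$, let $Z_\varepsilon$ consist of the points $(x_i,z=\varepsilon t_i)$ of $X_1\times X_2$. It suffices to show that $\ev_{Z_\varepsilon}$ is injective on $U$ for some $\varepsilon$.

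Suppose not, and fix a norm on $U$. For every small $\varepsilon\neq 0$, pick $u^\varepsilon\in U$ of norm one vanishing on $Z_\varepsilon$. After trivializing $G$ near $y$, we have expansions
$$
u^\varepsilon=\sum_{j<b}u_j^\varepsilon z^j+O(z^b),\qquad u_j^\varepsilon\in V\otimes G_y,
$$
where the remainder is bounded uniformly in $\varepsilon$. The vanishing on $Z_\varepsilon$ gives
$$
\sum_{j<b}t_i^j\,\varepsilon^ju_j^\varepsilon(x_i)=O(\varepsilon^b)\qquad\text{for }1\leq i\leq s.
$$
The left hand sides form the image of $\sum_{j<b}\varepsilon^ju_j^\varepsilon\otimes t^j$ under the map (\ref{line}) tensored with $G_y$. This linear map is injective and does not depend on $\varepsilon$. Hence $\varepsilon^ju_j^\varepsilon=O(\varepsilon^b)$, and $u^\varepsilon_j$ tends to zero for every $j<b$. Any accumulation point of the $u^\varepsilon$ as $\varepsilon\to 0$ is then a vector of norm one in $U\cap(V\otimes H^0(G(-by)))$, contradicting (\ref{residual}).
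\end{proof}

Applying Lemma \ref{horace} once in each direction, we obtain the following bound on a product of elliptic curves. Note that $kk'/n^2$ is the lower bound given by counting dimensions.

\begin{prop}\label{product}
Let $k,k'\geq n$. There exist smooth curves $X_1$, $X_2$ of genus one, and regular bundles $A$ on $X_1$ and $G$ on $X_2$, of rank $n$ and degrees $k$ and $k'$, such that
$$
\sigma(H^0(A),H^0(G))<\frac{kk'}{n^2}+4.
$$
\end{prop}
\begin{proof}
Write $k'=bn+c$ with $b\geq 0$ and $n\leq c<2n$, and set $a:=\lfloor k/n\rfloor+1$. By Lemma \ref{cycle}, we can choose regular bundles $A$ of degree $k$ and $G_0$ of degree $c$, on smooth curves $X_1$ and $X_2$ of genus one, such that
$$
\sigma(H^0(A),P_b)\leq\left\lceil\frac{kb}n\right\rceil,\qquad\sigma(H^0(G_0),P_a)\leq\left\lceil\frac{ca}n\right\rceil.
$$
If $b=0$, the first condition is omitted. Fix $x\in X_1$ and $y\in X_2$, and set $G:=G_0(by)$. Lemma \ref{horace} gives
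$$
\sigma(H^0(A),H^0(G))\leq\left\lceil\frac{kb}n\right\rceil+\sigma(H^0(A),H^0(G_0)),
$$
and this is trivially true for $b=0$ as well.

The bundle $A(-ax)$ is semistable of negative degree, so it has no sections. Lemma \ref{horace}, with the two curves interchanged, thus yields
$$
\sigma(H^0(G_0),H^0(A))\leq\sigma(H^0(G_0),P_a).
$$
Altogether, we find
\begin{equation}\label{explicit}
\sigma(H^0(A),H^0(G))\leq\left\lceil\frac{kb}n\right\rceil+\left\lceil\frac{ca}n\right\rceil.
\end{equation}
The right hand side is strictly smaller than
$$
\frac{kb}n+\frac cn\left(\frac kn+1\right)+2=\frac{kk'}{n^2}+\frac cn+2,
$$
and we conclude because $c<2n$.
\end{proof}

\section{Non-emptiness of Brill-Noether loci}
For Theorem \ref{main}, we use two elliptic curves meeting at $g-1$ points.

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis $\rho>4n^2$ is equivalent to $kk'/n^2\leq g-5$. Take $X_1$, $X_2$, $A$, $G$ as in Proposition \ref{product}, and set $V:=H^0(A)$ and $W:=H^0(G)$. Then $\sigma(V,W)<g-1$, so Proposition \ref{gluing} applies with $s=g-1$. The curve $X$ has arithmetic genus $g$. For a general $\phi\in\Phi$, the bundle $E_\phi$ has degree $k-k'+n(g-1)=d$, it satisfies $H^0(E_\phi)=V$, and $(E_\phi,V)$ is a Petri system.

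The restrictions $A$ and $G^*$ of $E_\phi$ are regular. Hence, there are only finitely many pairs of nonzero proper subbundles $F_1\subset A$ and $F_2\subset G^*$ with $\mu(F_1)=\mu(A)$ and $\mu(F_2)=\mu(G^*)$. By Proposition \ref{gluing}(a), the map $\phi_1$ is a general isomorphism, so it does not send $F_{1,x_1}$ to $F_{2,y_1}$ for any of these pairs. Thus $E_\phi$ has no critical pair, and Proposition \ref{smoothing} gives both statements.
\end{proof}

For the other two theorems, we use an elliptic curve and a rational curve meeting at $g$ points.

\begin{proof}[Proof of Theorem \ref{slope}]
If $k'\leq 0$, every bundle of rank $n$ and degree $d$ has at least $k$ sections by the Riemann-Roch Theorem. Otherwise, set $b:=\lceil k'/n\rceil$ and $m:=k+bn-k'\geq k$. Let $(X_1,A,V)$ be given by Lemma \ref{cycle}, and take
$$
X_2:=\PP^1,\qquad G:=\oo_{\PP^1}(b-1)^{\oplus n},\qquad W:=H^0(G)=P_b^{\oplus n}.
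$$
The map $\ev_Z$ is the direct sum of $n$ copies of the map (\ref{line}). Therefore,
$$
\sigma(V,W)=\sigma(V,P_b)\leq\left\lceil\frac{kb}{n}\right\rceil\leq g-1,
$$
and Proposition \ref{gluing} applies with $s=g$. The curve $X$ has arithmetic genus $g$. For a general $\phi\in\Phi$, we obtain a Petri system $(E_\phi,V)$ of degree $m-bn+n(g-1)=d$. Both $A$ and $G^*\simeq\oo_{\PP^1}(g-1-b)^{\oplus n}$ are semistable, so the first assertion follows from Proposition \ref{smoothing}.

For the second assertion, set $k_0':=k-d_0+n(g-1)$, so that $kk'_0\leq n^2(g-1)$. If $d\geq d_0+n-1$, then $n\lceil k'/n\rceil\leq k'+n-1\leq k'_0$, and the first assertion applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Replacing $E$ with $E^\vee\otimes\omega_C$ interchanges $k$ and $k'$. It preserves $\rho$, $\gcd(n,d)$, (semi)stability and the Petri map. We may thus assume $k'=bn$ with $b\geq 1$. Then $\rho\equiv 1\pmod n$, so that $\rho\geq 1$, that is, $kb\leq n(g-1)$. Statement (i) now follows from Theorem \ref{slope}.

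We keep the notation of the previous proof. Here $m=k$, so $V=H^0(A)=H^0(E_\phi)$. By Proposition \ref{smoothing}, it remains to exclude critical pairs for a general $\phi\in\Phi$. If $\gcd(n,d)=1$, then $\gcd(n,k)=1$ because $d\equiv k\pmod n$. In this case $A$ is stable and there are none. We therefore assume $\rho>1$, that is,
\begin{equation}\label{strict}
kb<n(g-1).
\end{equation}

For a direct summand $F$ of $A$, let $\Xi(F)\subset\bigoplus_{i=1}^gF_{x_i}^\vee$ be the annihilator of the image of $H^0(F)\otimes P_b$ under (\ref{line}). Trivializing $\oo_{\PP^1}(b-1)$ on the affine line, we identify each $G_{y_i}^\vee$ with $\CC^n$. Then $\Phi=\Xi(A)^{\oplus n}$: an element $\phi\in\Phi$ is an $n$-tuple $(\xi_1,\ldots,\xi_n)$ of elements of $\Xi(A)$, and the $j$-th coordinate of $\phi_i:A_{x_i}\to\CC^n$ is the $i$-th component of $\xi_j$.

Let $F\subset A$ be one of the finitely many subbundles of slope $\mu(A)$ and rank $f$ with $0<f<n$. Writing $A=F\oplus F'$, we have $\Xi(A)=\Xi(F)\oplus\Xi(F')$. Since $h^0(F)=fk/n$, inequality (\ref{strict}) gives
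$$
\dim\Xi(F)\geq gf-\frac{fkb}{n}>f.
$$
As $n>f$, for a general $\phi$ the components of $\xi_1,\ldots,\xi_n$ in $\Xi(F)$ span a space of dimension at least $f+1$.

On the other hand, a subbundle of $G^*$ of rank $f$ and slope $\mu(G^*)$ has the form $U\otimes\oo_{\PP^1}(g-1-b)$ for an $f$-dimensional subspace $U\subset\CC^n$. If it formed a critical pair with $F$, we would have $\phi_i(F_{x_i})=U$ for all $i$. Each linear form vanishing on $U$ would then give a linear relation among the components of $\xi_1,\ldots,\xi_n$ in $\Xi(F)$. These components would span a space of dimension at most $f$, a contradiction.
\end{proof}

We end with two remarks on the error term in Theorem \ref{main}.

\begin{rem}\label{quadratic}
By \cite{mercat1}, a semistable bundle of rank $n$ and degree $d$ with $n<d<2n$ has at most $n+(d-n)/g$ sections. Fix $g\geq 3$ and, for $m\geq 1$, take
$$
n=2gm,\qquad d=3gm,\qquad k=(2g+1)m+1.
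$$
Then $k,k'\geq n$, and no smooth curve of genus $g$ carries a semistable bundle with these invariants. However,
$$
\rho=(g-1)m^2-(2g^2-g+2)m,
$$
so $\rho/n^2$ tends to $(g-1)/(4g^2)>0$ as $m\to\infty$. Hence, any lower bound on $\rho$ that depends only on $n$ and $g$ and guarantees existence for all $k,k'\geq n$ cannot be $o(n^2)$.
\end{rem}

\begin{rem}
The proof of Theorem \ref{main} only requires the right hand side of (\ref{explicit}) to be smaller than $g-1$, and this gives better constants in low rank. If $n=2$ and both $k$ and $k'$ are odd, that quantity is at most $(kk'+7)/4$, so $\rho>8$ suffices. Together with Theorem \ref{sharp}, this proves statement (i) in rank two for all $k,k'\geq 2$ with $\rho\geq 0$, except possibly when $k$ and $k'$ are odd and $\rho\in\{0,2,4,6,8\}$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ah} J.~Alexander, A.~Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. \textbf{140} (2000), 303--325.

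\bibitem{atiyah} M.~F.~Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. (3) \textbf{7} (1957), 414--452.

\bibitem{bbn} U.~N.~Bhosle, L.~Brambila-Paz, P.~E.~Newstead, \emph{On linear series and a conjecture of D.~C.~Butler}, Internat. J. Math. \textbf{26} (2015), arXiv:1304.4495.

\bibitem{bgn} L.~Brambila-Paz, I.~Grzegorczyk, P.~E.~Newstead, \emph{Geography of Brill-Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997), 645--669.

\bibitem{bmno} L.~Brambila-Paz, V.~Mercat, P.~E.~Newstead, F.~Ongay, \emph{Nonemptiness of Brill-Noether loci}, Internat. J. Math. \textbf{11} (2000), 737--760.

\bibitem{bn} L.~Brambila-Paz, P.~E.~Newstead, \emph{New examples of twisted Brill-Noether loci II}, arXiv:2601.11855.

\bibitem{caporaso} L.~Caporaso, \emph{Brill-Noether theory of binary curves}, Math. Res. Lett. \textbf{17} (2010), 243--262.

\bibitem{clv} I.~Coskun, E.~Larson, I.~Vogt, \emph{Stability of natural bundles on curves}, arXiv:2602.03944.

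\bibitem{hhn} G.~H.~Hitching, M.~Hoff, P.~E.~Newstead, \emph{Nonemptiness and smoothness of twisted Brill-Noether loci}, Ann. Mat. Pura Appl. \textbf{200} (2021), 685--709.

\bibitem{hoffmann} N.~Hoffmann, \emph{Moduli stacks of vector bundles on curves and the King-Schofield rationality proof}, in: Cohomological and geometric approaches to rationality problems, Progr. Math. \textbf{282}, Birkh\"auser, 2010, 133--148.

\bibitem{kempf} G.~Kempf, \emph{Schubert methods with an application to algebraic curves}, Publ. Math. Centrum, Amsterdam, 1971.

\bibitem{kl} S.~L.~Kleiman, D.~Laksov, \emph{On the existence of special divisors}, Amer. J. Math. \textbf{94} (1972), 431--436.

\bibitem{langton} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem{mercat1} V.~Mercat, \emph{Le probl\`eme de Brill-Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. \textbf{506} (1999), 1--41.

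\bibitem{mercat2} V.~Mercat, \emph{Le probl\`eme de Brill-Noether et le th\'eor\`eme de Teixidor}, Manuscripta Math. \textbf{98} (1999), 75--85.

\bibitem{newstead} P.~E.~Newstead, \emph{Higher rank Brill-Noether theory and coherent systems: open questions}, Proyecciones \textbf{41} (2022).

\bibitem{teixidor} M.~Teixidor i Bigas, \emph{Brill-Noether theory for stable vector bundles}, Duke Math. J. \textbf{62} (1991), 385--400.

\bibitem{tu} L.~W.~Tu, \emph{Semistable bundles over an elliptic curve}, Adv. Math. \textbf{98} (1993), 1--26.

\end{thebibliography}

\end{document}
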